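# The Gelfand–Tsetlin branching law for all irreducible representations of GL(n+1, ℂ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $\mathrm{Hom}_{\mathrm{GL}_n(\mathbb C)}(\pi,\sigma)$ for all irreducible Casselman–Wallach representations $\pi$ of $\mathrm{GL}_{n+1}(\mathbb C)$ and $\sigma$ of $\mathrm{GL}_n(\mathbb C)$. The space is nonzero exactly when the Langlands parameters satisfy a two-dimensional version of the Gelfand–Tsetlin interlacing inequalities. No unitarity, genericity, regularity or integrality is assumed.

## 1. Introduction

Let $G=\mathrm{GL}_{n+1}(\mathbb C)$ and $H=\mathrm{GL}_n(\mathbb C)$. Neretin [Ne] starts from the interlacing law for restricting finite-dimensional representations of $G$ to $H$, and proposes to continue the picture to infinite-dimensional representations. We extend the law itself to all irreducible representations. (His conjecture on the Plancherel decomposition is a separate question, not treated here.) Representations are Casselman–Wallach representations, and maps between them are continuous.

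### Statement

A pair $p=(a,b)\in\mathbb C^2$ with $a-b\in\mathbb Z$ defines the character $\chi_p(z)=z^a\bar z^b$. For a multiset $P$ of $m$ such pairs, the *standard module* $I(P)$ is the normalized induction of the $\chi_p$ from the upper triangular subgroup, with $\mathrm{Re}(a+b)$ non-increasing. It has a unique irreducible quotient $\pi(P)=I(P)/\mathrm{rad}\,I(P)$. This parametrizes the irreducible representations of $\mathrm{GL}_m(\mathbb C)$, and $\pi(P)^\vee=\pi(-P)$ [Du].

Given two such multisets, we order $P\sqcup Q$, treating repeated elements as distinct. We write $u\succ v$ if either

- both lie in $P$ or both lie in $Q$, and $u-v\in\mathbb Z_{>0}^2$; or
- one lies in $P$ and the other in $Q$, and $u-v\in(\frac12+\mathbb Z_{\ge0})^2$.

**Definition.** $Q$ *separates* $P$ if the following holds for every $k$. Whenever $S,S'\subset P$ are $k$-element subsets with a bijection $p\mapsto p'$ such that $p\succ p'$, at least $k$ elements of $Q$ lie below some element of $S$ and above some element of $S'$. We say that $P$ and $Q$ *interlace* if each separates the other.

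By Dilworth's theorem, interlacing says that every order-convex $\Omega\subset P\sqcup Q$ satisfies
$$-\mathrm{width}(Q\cap\Omega)\ \le\ |P\cap\Omega|-|Q\cap\Omega|\ \le\ \mathrm{width}(P\cap\Omega),$$
where width is the largest size of an antichain.

We also use the following spaces of matrices:
$$\mathbb A=\{A:\mathbb C^Q\to\mathbb C^P\mid A_{pq}=0\text{ unless }p\prec q\},$$
$$\mathbb B=\{B:\mathbb C^P\to\mathbb C^Q\mid B_{qp}=0\text{ unless }q\prec p\},$$
$$\mathfrak n_P=\{\zeta\in\mathrm{End}\,\mathbb C^P\mid \zeta_{p'p}=0\text{ unless }p'\prec p\},$$
and similarly $\mathfrak n_Q$.

**Theorem 1.** *Let $|P|=n+1$ and $|Q|=n$. The following are equivalent.*

(a) *$\mathrm{Hom}_H(\pi(P),\pi(Q))\neq0$.*

(b) *$P$ and $Q$ interlace.*

(c) *The maps $(A,B)\mapsto AB\in\mathfrak n_P$ and $(A,B)\mapsto BA\in\mathfrak n_Q$ on $\mathbb A\times\mathbb B$ are both dominant.*

The operator is always given by a Rankin–Selberg integral, by the next result.

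**Theorem 2.** *The space of $\mathrm{Lie}(H)$-invariant linear forms on the Harish-Chandra module of $I(P)\otimes I(-Q)$ is one-dimensional. It is spanned by the normalized Rankin–Selberg functional $\ell$. In particular, all such forms are continuous.*

**Examples.**

1. Finite-dimensional representations correspond to chains. Then (b) reads $p_1\succ q_1\succ p_2\succ\dots\succ q_n\succ p_{n+1}$, which is the classical law.
2. Generic representations correspond to antichains, for which (b) always holds.
3. Let $P$ contain $(1,2),(2,1),(-1,0),(0,-1)$, and let $Q$ contain $r$ copies of $(\frac12,\frac12)$. Take all remaining elements in general position. Then the Hom space is nonzero exactly when $r\ge2$.

### Earlier results and what is new

The Hom space has dimension at most one [AG, SZ], and is nonzero for generic pairs [Ja]. Gourevitch and Sayag [GS] found a necessary condition on annihilator varieties. Chen and Chen [CC] proved that Gan–Gross–Prasad relevance [GGP] is necessary for unitary pairs, and Boisseau [Bo] proved that it is sufficient for pairs of Arthur type. Wu and Zhang [WZ] computed the Euler–Poincaré characteristic and proved Ext-vanishing for generic pairs.

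Over $p$-adic fields, Chan [Ch1] solved the general problem by a criterion involving sequences of derivatives and integrals; Pattanayak [Pa] gave an algorithm for it. Multiplicity one for smooth standard modules is due to Chan [Ch2] in the $p$-adic case. The arXiv version of that paper also has archimedean results of this kind.

To my knowledge, no criterion for arbitrary irreducible pairs was known over an archimedean field for general $n$. Theorem 1 gives one over $\mathbb C$, in closed form. Theorem 2 also appears to be new in its algebraic form, where continuity is not assumed.

Condition (c) is inspired by Yun's moment-map description of relevance in [GGP]. The geometry in §4 is suggested by Koszul duality [So] and relative Langlands duality [BZSV]. The strategy of descending a unique functional from standard modules is used in [Ch1].

Section 2 proves (b)⇒(c). Sections 3 and 4 turn (a) into a statement about intersection cohomology. Sections 5 and 6 then give (c)⇒(a) and (a)⇒(b).

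## 2. Interlacing implies dominance

**Proposition 3.** *For multisets of any sizes, (b) implies (c).*

*Proof.* Both conditions split over congruence classes modulo $\mathbb Z^2$. After a translation we may assume $P\subset\mathbb Z^2$ and $Q\subset(\frac12+\mathbb Z)^2$.

Induct on $|P|+|Q|$. Choose a maximal element of $P\sqcup Q$; by symmetry assume it lies in $P$. Deleting it preserves interlacing, so by induction the map $BA$ is dominant. Choose $(A,B)$ general, so that the differential of $BA$ is surjective and every submatrix of $AB$ has its largest rank on $\mathbb A\times\mathbb B$. We show that the differential of $AB$ is surjective.

*Step 1: two modules.* Take a large finite square grid in $(\frac12\mathbb Z)^2$, with the coordinatewise order $\le$. A *module* will mean a functor from this poset to vector spaces. Put $p^-=p-(\frac12,\frac12)$. For a module $L$ define
$$\partial_L:\bigoplus_{q\in Q}L(q)\to\bigoplus_{p\in P}L(p^-),\qquad (m_q)\mapsto\Big(\sum_{q\prec p}B_{qp}m_q\Big)_p .$$

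Let $V=\mathbb C^P$ and $W=\mathbb C^Q$. Let $V_{\le t}$ be the span of the basis vectors indexed by $p\le t$. Let $V^{>t}$ be the coordinate quotient indexed by the $p$ that exceed $t$ strictly in both coordinates. Use the same notation for $W$, and put
$$\mathcal M(t)=V_{\le t}/AW_{\le t},\qquad \mathcal J(t)=\ker(A:W^{>t}\to V^{>t}).$$
Since $\bigoplus_pV_{\le p^-}=\mathfrak n_P$, we have
$$\mathrm{coker}\,\partial_{\mathcal M}=\mathfrak n_P/(\mathbb AB+A\mathbb B).$$
This is the cokernel of the differential of $AB$.

An element of $\ker\partial_{\mathcal J}$ is a matrix $(\eta_{q'q})_{q'\succ q}$ with $(A\eta)_{pq}=0$ for $p\succ q$ and $(\eta B)_{qp}=0$ for $q\succ p$. Under the trace pairing, $\eta$ annihilates $\mathbb BA+B\mathbb A=\mathfrak n_Q$. Hence $\ker\partial_{\mathcal J}=0$.

*Step 2: rectangles.* For a product of intervals $\Omega$, let $\mathbb C_\Omega$ be the module equal to $\mathbb C$ on $\Omega$, with identity maps, and zero elsewhere. We claim there is an exact sequence
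$$0\to\mathcal M\to\mathcal C\to\mathcal J\to0$$
in which $\mathcal C$ is a direct sum of modules $\mathbb C_\Omega$.

The two coordinates give two increasing filtrations on each of $V$ and $W$. These make $A$ a morphism of representations of the type A quiver
$$\cdots\to Y_a\to\cdots\to Y_\infty\leftarrow\cdots\leftarrow\bar Y_b\leftarrow\cdots .$$
To a representation $Y$ attach the complex of modules $K_Y(a,b)=[Y_a\oplus\bar Y_b\to Y_\infty]$, in degrees $0$ and $1$. This construction is exact in $Y$. We have $H^0K_V(t)=V_{\le t}$ and $H^1K_V(t)=V^{>t}$. The long exact sequence therefore gives the required sequence, with $\mathcal C=H^0K_{\mathrm{cone}(A)}$.

The category of quiver representations is hereditary, so $\mathrm{cone}(A)\cong\mathrm{coker}\,A\oplus(\ker A)[1]$. Hence $\mathcal C\cong H^0K_{\mathrm{coker}A}\oplus H^1K_{\ker A}$. Every representation is a sum of interval representations $Y$. If the interval contains $\infty$, then $H^0K_Y$ and $H^1K_Y$ are the modules of two opposite quadrants, possibly empty. Otherwise $H^0K_Y$ is the module of a strip and $H^1K_Y=0$. This proves the claim.

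*Step 3: a rank argument.* By the snake lemma, $\mathrm{coker}\,\partial_{\mathcal M}$ injects into $\mathrm{coker}\,\partial_{\mathcal C}$. Suppose it is nonzero. Then some $\zeta\in\mathfrak n_P$ has nonzero image in $\mathrm{coker}\,\partial_{\mathbb C_\Omega}$ under some morphism $\mathcal M\to\mathbb C_\Omega$. Put
$$S'=P\cap\Omega,\qquad S=\{p:p^-\in\Omega\},\qquad Q'=Q\cap\Omega .$$
The morphism gives a row vector $f\in\mathbb C^{S'}$ with $fA_{S'Q'}=0$. A linear form on the cokernel that detects $\zeta$ gives $u\in\mathbb C^S$ with $B_{Q'S}u=0$ and $f\zeta_{S'S}u\ne0$.

By convexity, $(AB)_{S'S}=A_{S'Q'}B_{Q'S}$. Thus $\zeta_{S'S}$ does not map the kernel of $(AB)_{S'S}$ into its image, and adding a small multiple of it raises the rank. Hence $\mathrm{rank}(AB)_{S'S}<k$, where $k$ is the largest size of a matching $p\succ p'$ from $S$ to $S'$.

Let $d$ be the largest number of vertex-disjoint paths $p\succ q\succ p'$ in the graph with three layers $S,Q,S'$. Specializing to $0$–$1$ matrices shows that $d\le\mathrm{rank}(AB)_{S'S}<k$. By Menger's theorem, some subsets $S_*,Q_*,S'_*$ of the layers, of total size $d$, meet all such paths. Remove from the matching the pairs that meet $S_*$ or $S'_*$. More than $|Q_*|$ pairs remain. Every $q$ between their upper and lower ends lies in $Q_*$. So $Q$ does not separate $P$, a contradiction. ∎

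## 3. The Rankin–Selberg functional on category $\mathcal O$

### 3.1. Deformed standard modules

Put $\mathbf G=G\times H$, with $H$ embedded diagonally and with maximal compact subgroup $K$. Let $U=U(\mathfrak{gl}_{n+1}\oplus\mathfrak{gl}_n)$, with centre $\mathcal Z$. A Harish-Chandra module for $\mathbf G$ is a $U$-bimodule: holomorphic derivatives act on the left, and antiholomorphic derivatives act on the right through transposition.

List $P$ and $-Q$ as pairs $(w_i,\lambda_i)$, with $\mathrm{Re}\,\lambda_i$ non-increasing in each factor. Call $\mu\in\lambda+\mathbb Z^{2n+1}$ *sorted* if $\mu_j-\mu_i\ge0$ whenever $i<j$ belong to the same factor and $\lambda_i=\lambda_j$. We arrange that $w$ is sorted.

Let $I(\mu)$ be the principal series with characters $(\mu_i,\lambda_i)$. In each factor, no character is $\succ$ an earlier one. Adjacent incomparable characters can be interchanged, because they induce an irreducible representation of $\mathrm{GL}_2$. So every $I(\mu)$ is isomorphic to a standard module. In particular it is generated by its minimal $K$-type, which has extreme weight $\mu-\lambda$ [Du].

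Let $R=\mathbb C[[x_1,\dots,x_{n+1},y_1,\dots,y_n]]$, with maximal ideal $\mathfrak m$, and put $\tau=(x,y)$. Let $I_R(\mu)$ be the $K$-finite principal series over $R$ with characters $(\mu_i+\tau_i,\lambda_i+\tau_i)$.

Let $\mathcal O$ be the deformed category $\mathcal O$ over $R$. Its Verma modules $\Delta(\mu)$ have highest weights $\mu-\rho+\tau$, for $\mu\in\lambda+\mathbb Z^{2n+1}$. Write $M(\mu)=\Delta(\mu)/\mathfrak m$, write $L(\mu)$ for its simple quotient, and write $\mathcal P(\mu)$ for the projective cover. Define
$$\mathcal H(M)=\text{the adjoint-finite part of }\mathrm{Hom}_R(\Delta(\lambda),M).$$
For a finite-dimensional algebraic representation $E$ of $\mathbf G$,
$$\mathrm{Hom}_K(E,\mathcal H(M))=\mathrm{Hom}_{\mathcal O}(E\otimes\Delta(\lambda),M).$$
Since $\lambda$ is dominant, $E\otimes\Delta(\lambda)$ is projective and $\mathcal H$ is exact. We use two results of Bernstein and Gelfand ([BG]; [Jn, Kap. 6]):

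- $\mathcal H(L(\mu))$ is irreducible for sorted $\mu$.
- $\mathcal H(E\otimes\Delta(\lambda))=E\otimes U_R$, where $U_R=U\otimes_{\mathcal Z}R$ and $\mathcal Z$ acts as on $\Delta(\lambda)$.

The second is usually stated modulo $\mathfrak m$. It lifts to $R$ by Nakayama's lemma on each $K$-type.

**Lemma 4.** *$\mathcal H(\Delta(\mu))\cong I_R(\mu)$. If $\mu$ is sorted and $E$ is irreducible with extreme weight $\mu-\lambda$, then $\mathcal P(\mu)$ is a summand of $E\otimes\Delta(\lambda)$.*

*Proof.* Let $\mu$ be sorted. Then $\Delta(\mu)$ occurs in a Verma flag of some summand $\mathcal P(\nu)$ of $E\otimes\Delta(\lambda)$. So $\nu-\lambda$ is a weight of $E$, and $\nu$ is reached from $\mu$ by a descending chain of integral reflections. A step $\kappa\mapsto s_\alpha\kappa$ increases $|\kappa-\lambda|^2$ by $2\langle\kappa,\alpha\rangle\langle\lambda,\alpha\rangle\ge0$. The first step increases it strictly, since $\mu$ is sorted. As $\mu-\lambda$ is extreme, $\nu=\mu$.

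Now let $\mu$ be arbitrary, and let $\mu^-$ be its sorted conjugate under the stabilizer of $\lambda$. A $K$-type $E'$ has multiplicity $\dim E'_{\mu-\lambda}$ in each of $\mathcal H(M(\mu))$, $\mathcal H(M(\mu^-))$ and $I(\mu)$. So $\mathcal H$ turns the inclusion $M(\mu^-)\subset M(\mu)$ into an isomorphism. By the first paragraph, projectivity and Nakayama's lemma, some map $E\otimes\Delta(\lambda)\to\Delta(\mu)$ induces a surjection $E\otimes U_R\to\mathcal H(\Delta(\mu))$.

The minimal $K$-type gives a second surjection $E\otimes U_R\to I_R(\mu)$. Over $\mathrm{Frac}\,R$, the first surjection is the projection onto the summand with left central character $\mu+\tau$. Since $I_R(\mu)$ is torsion-free and has this central character, the second factors through the first. The resulting surjection is bijective, because the $K$-multiplicities agree. ∎

### 3.2. Whittaker functions and zeta integrals

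Fix a generic character of the maximal unipotent subgroup of $\mathbf G$ that is trivial on the maximal unipotent subgroup $N_H$ of $H$. We use the following results.

**(W)** [Wa, Ch. 15; CHM]. The functor of continuous Whittaker functionals is exact on Casselman–Wallach representations. On a principal series this space is spanned by the Jacquet functional $\mathrm{Wh}_{\mu,\tau}$, which is entire in $\tau$ and never zero.

**(RS)** [Ja, §§2, 5, 8; CPS]. For $f$ in the compact picture, the integral
$$\Psi(s,\tau,f)=\int_{N_H\backslash H}\mathrm{Wh}_{\mu,\tau}(hf)\,|\det h|_{\mathbb C}^{s-1/2}\,dh$$
converges absolutely for $\mathrm{Re}\,s\gg0$, locally uniformly in $\tau$. Its quotient by the Rankin–Selberg factor $L_\mu(s,\tau)$ is entire in $(s,\tau)$ and continuous in $f$. On a standard module, this quotient is a nonzero functional for every $s$.

Write the characters of $I(\mu)$ as $p_i$ in the first factor and $-q_j$ in the second. Then $L_\mu(s,\tau)=\prod_{i,j}L(s+x_i+y_j,\chi_{p_i-q_j})$, where $L(s,\chi_{(a,b)})=\Gamma_{\mathbb C}(s+\max(a,b))$. So $L_\mu(\frac12,\tau)^{-1}$ is a unit of $R$ times
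$$\varepsilon_\mu=\prod_{p_i\prec q_j}(x_i+y_j).$$
Taking Taylor series in $\tau$ at $s=\frac12$ gives an invariant **surjection**
$$\Psi_\mu:I_R(\mu)\to\varepsilon_\mu^{-1}R .$$
Up to a nonzero constant, the normalized Rankin–Selberg functional is $\ell=\varepsilon_w\Psi_w\bmod\mathfrak m$.

Let $\mathbb V=\bigoplus_{\nu\text{ antidominant}}\mathrm{Hom}(\mathcal P(\nu),-)$ be Soergel's functor. It is exact, and $\mathbb V\Delta(\mu)$ is free of rank one. Put $D=\prod_{i,j}(x_i+y_j)$.

**Lemma 5.** *There are identifications $\mathbb V\Delta(\mu)=R$ with the following property. If $M$ has a Verma flag and $v\in\mathcal H(M)$, there is a unique $\Psi(v)\in\mathbb VM[1/D]$ such that*
$$\mathbb Vf(\Psi(v))=\Psi_\mu(\mathcal Hf(v))\qquad\text{for all }\mu\text{ and all }f:M\to\Delta(\mu).$$

*Proof.* For $M$ of finite length, let $\mathbb W(M)$ be the dual of the space of continuous Whittaker functionals on the globalization of $\mathcal H(M)$. By (W), $\mathbb W$ is exact and one-dimensional on each $M(\mu)$. Each $M(\mu)$ has exactly one antidominant composition factor, and that factor is itself a Verma module. So $\mathbb W(L(\nu))$ is one-dimensional for antidominant $\nu$ and zero otherwise.

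For each antidominant $\nu$, lift a generator to a compatible system in the spaces $\mathbb W(\mathcal P(\nu)/\mathfrak m^k)$. This defines a natural map $\mathbb V\to\mathbb W$. It is bijective on simple modules, hence on all modules of finite length. The Jacquet functional gives surjections $\mathbb W(\Delta(\mu)/\mathfrak m^k)\to R/\mathfrak m^k$, which are bijective by length. Their limit is our identification $\mathbb V\Delta(\mu)=R$.

Now let $M$ have a Verma flag. Choose generators $f_i:M\to\Delta(\mu^{(i)})$, $1\le i\le r$, of $\bigoplus_\mu\mathrm{Hom}(M,\Delta(\mu))$. They embed $\mathbb VM$ in $R^r$, because $M$ is a direct sum of Verma modules over $\mathrm{Frac}\,R$. For $g\in\mathbf G$, evaluate Whittaker functionals on $gv$ modulo each $\mathfrak m^k$. This shows that
$$\big(\mathrm{Wh}_{\mu^{(i)},\tau}(g\cdot\mathcal Hf_i(v))\big)_i\in\mathbb VM\subset R^r .$$

A submodule of $R^r$ is $\mathfrak m$-adically closed. So $\mathbb VM$ is defined by linear conditions, each involving finitely many Taylor coefficients. These conditions survive integration for $\mathrm{Re}\,s\gg0$, division by $\prod_iL_{\mu^{(i)}}(s,\tau)$, and analytic continuation to $s=\frac12$. Hence $\prod_i\varepsilon_{\mu^{(i)}}$ times the vector $(\Psi_{\mu^{(i)}}(\mathcal Hf_i(v)))_i$ lies in $\mathbb VM$. Since each $\varepsilon_\mu$ divides $D$, the lemma follows. ∎

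### 3.3. The lattice of zeta integrals

Let $\Phi(M)$ be the $\mathrm{Lie}(H)$-coinvariants of $\mathcal H(M)$. This functor is right exact. For $M$ with a Verma flag, put
$$\Lambda(M)=\{\psi\in\mathbb VM[1/D]:\ \varepsilon_\mu\mathbb Vf(\psi)\in R\ \text{ for all }\mu\text{ and all } f:M\to\Delta(\mu)\}.$$
Lemma 5 gives a natural map $\Psi:\Phi(M)\to\Lambda(M)$.

**Proposition 6.** *The map $\Psi$ is always surjective, and it is bijective for $M=\Delta(w)$.*

*Proof.* Consider an exact sequence $0\to M'\to M\to\Delta(\mu)\to0$ of modules with Verma flags. We first show that
$$0\to\Lambda(M')\to\Lambda(M)\to\Lambda(\Delta(\mu))\tag{1}$$
is exact. Let $\psi\in\Lambda(M)\cap\mathbb VM'[1/D]$ and $f:M'\to\Delta(\nu)$. The group $\mathrm{Ext}^1(\Delta(\mu),\Delta(\nu))$ vanishes if $\mu=\nu$. Otherwise it is killed by a difference of central characters, which we can take to be a nonzero element of $\mathbb C[x]$ or of $\mathbb C[y]$. So $cf$ extends to $M$ for some $c$ coprime to $D$. Then $\varepsilon_\nu\mathbb Vf(\psi)\in c^{-1}R\cap R[1/D]=R$, which proves (1).

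The map $\Psi$ is surjective on Verma modules by (RS). Surjectivity in general follows from (1) by induction on the length of the flag.

Next take $M=E\otimes\Delta(\lambda)$, and let $\mathfrak h$ be the diagonal $\mathfrak{gl}_n$. Then
$$\Phi(M)=(E\otimes U/U\mathfrak h)^H\otimes_{\mathcal Z}R .$$
The associated graded of the first factor is $(E\otimes\mathbb C[\mathfrak{gl}_{n+1}])^H$. The algebra $\mathrm{gr}\,\mathcal Z$ maps isomorphically onto $\mathbb C[\mathfrak{gl}_{n+1}]^H$, which is generated by the coefficients of the characteristic polynomials of a matrix and of its $n\times n$ corner.

The algebra $\mathbb C[\mathfrak{gl}_{n+1}]$ is free over these invariants (cf. [Kn]). Indeed, by the Hilbert–Mumford criterion the null cone has dimension at most $\binom{n+1}2+\binom n2=n^2$, so the $2n+1$ invariants form a regular sequence. The general fibre is a free $H$-orbit. So the graded module is free of rank $\dim E$, and $\Phi(M)$ is generated by $\dim E$ elements. It surjects onto $\Lambda(M)$, which has rank $\dim E$. Hence $\Psi$ is bijective for this $M$.

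By Lemma 4, some such $M$ surjects onto $\Delta(w)$ with a kernel $M'$ that has a Verma flag. Surjectivity for $M'$ and (1) give $\Phi(\Delta(w))=\Lambda(M)/\Lambda(M')=\Lambda(\Delta(w))$. ∎

Thus $\Phi(\Delta(w))\cong\varepsilon_w^{-1}R$. Reducing modulo $\mathfrak m$ proves **Theorem 2**.

We have $\mathrm{Hom}_H(\pi,\sigma)=\mathrm{Hom}_H(\pi\hat\otimes\sigma^\vee,\mathbb C)$ [KoS, Ch. 5]. So Theorem 2 gives
$$\text{(a)}\iff \ell\text{ vanishes on }\mathrm{rad}\,I(P)\otimes I(-Q)\text{ and on }I(P)\otimes\mathrm{rad}\,I(-Q).\tag{2}$$
The two conditions are exchanged by $(P,Q)\mapsto(-Q,-P)$. We study the first. Nothing below depends on which multiset is larger.

## 4. A geometric criterion

From now on, weights refer to the first factor. Write $p_i=(w_i,\lambda_i)$ and $q_j=(c_j,d_j)$. On $V=\mathbb C^P$ define filtrations
$$F^\mu_a=\mathrm{span}\{e_i:a-\mu_i\in\mathbb Z_{\ge0}\},\qquad a\in\mathbb C .$$
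Consider the block subgroup of $\mathrm{GL}(V)$ defined by the classes of the $\lambda_i$ modulo $\mathbb Z$. Let $X$ be its orbit through $F^w$, a product of partial flag varieties. Let $B^-$ be its lower triangular subgroup, which fixes $F^\lambda$.

The torus-fixed points of $X$ are the $F^\mu$ with $\mu$ in the block of $w$. The cell $C_\mu=B^-F^\mu$ satisfies
$$\mathrm{codim}\,C_\mu=\#\{i<j:\mu_i-\mu_j\in\mathbb Z_{>0}\}.\tag{3}$$
Let $\mathrm{IC}_\mu$ be the intersection complex of $\overline{C_\mu}$. Put
$$\mathbb E=\bigoplus_jF^\lambda_{d_j-1/2},\qquad Z=\{(F,v)\in X\times\mathbb E:\ v_j\in F_{c_j-1/2}\text{ for all }j\}.$$
The variety $Z$ is $B^-$-stable. Over $C_\mu$ it is a vector bundle, whose fibre at $F^\mu$ we call $Z_\mu$. Note that $Z_w=\mathbb A$.

Let $T$ be the product of the diagonal torus and the torus scaling the $v_j$. Then $H^*_T(\mathrm{pt})=\mathbb C[x,y]$, and the Euler class of $Z_\mu$ is $\varepsilon_\mu$.

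For a complex $\mathcal K$ on $X$, we use the same letter for its pullbacks, and write $\mathcal K_\mu$ for its stalk at $F^\mu$. Restriction and the Thom isomorphism define, up to a shift in degree,
$$s_\mu:H^*_Z(X\times\mathbb E;\mathcal K)\to H^*_{Z_\mu}(\mathbb E;\mathcal K_\mu)\cong H^*(\mathcal K_\mu).$$
We say that $(P,Q)$ has **property (V)** if $s_w=0$ for $\mathcal K=\mathrm{IC}_\nu$, for every $\nu\neq w$.

**Proposition 7.** *$\ell$ vanishes on $\mathrm{rad}\,I(P)\otimes I(-Q)$ if and only if (V) holds.*

*Proof.* We use the following form of Soergel's theorem [So, Fi, BM]. After extension of scalars to $R$, the module $\mathbb V\mathcal P(\nu)$ is isomorphic to $H^*_T(X;\mathrm{IC}_\nu)$. Under this isomorphism the forms $\mathbb Vf$, for $f:\mathcal P(\nu)\to\Delta(\mu)$, are exactly the linear forms that factor through the equivariant stalk at $F^\mu$.

(Fiebig [Fi] proves, including singular and non-integral blocks, that $\mathbb V$ is fully faithful on deformed Verma flags and sends $\mathcal P(\nu)$ to the sections of the Braden–MacPherson sheaf. That sheaf is identified with equivariant intersection cohomology in [BM].)

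Let $\Lambda_\nu$ be $\Lambda$ of the outer product of $\mathcal P(\nu)$ with the fixed Verma module of the second factor. The radical of $M(w)$ is the sum of the images of the $\mathcal P(\nu)$ with $\nu\ne w$. The functor $\mathcal H$ takes it to $\mathrm{rad}\,I(P)$, since $w$ is sorted. By Proposition 6, the vanishing of $\ell$ is therefore equivalent to
$$\varepsilon_w\psi_w\in\mathfrak m\,H_T^*((\mathrm{IC}_\nu)_w)\qquad\text{for all }\nu\neq w,\ \psi\in\Lambda_\nu,\tag{4}$$
where $\psi_\mu$ denotes the stalk of $\psi$.

Fix $\mathcal K=\mathrm{IC}_\nu$, and extend all equivariant cohomology to $R$. Forgetting supports and dividing by the Euler class of $\mathbb E$ gives
$$\theta:H^*_{T,Z}(X\times\mathbb E;\mathcal K)\to H^*_T(X;\mathcal K)[1/D].$$
We have $\varepsilon_\mu\theta(\beta)_\mu=s_\mu(\beta)$, so the image of $\theta$ lies in $\Lambda_\nu$. We claim that it equals $\Lambda_\nu$.

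Exhaust $X$ by open unions of cells $O$, adding one cell $i_\mu:C_\mu\to O$ at a time. The stalks and costalks of $\mathcal K$ lie in degrees of one parity. So the resulting long exact sequences, with or without supports in $Z$, are short exact sequences of free modules. In both cases the piece contributed by $C_\mu$ is $G_\mu=H_T^*(C_\mu;i_\mu^!\mathcal K)$, by the Thom isomorphism. On this piece $\theta$ is multiplication by $\varepsilon_\mu^{-1}$.

Suppose $\psi\in\Lambda_\nu$ vanishes on $O\setminus C_\mu$. Then $\psi|_O\in G_\mu[1/D]$. By the localization theorem, $G_\mu$ embeds in the equivariant stalk, with cokernel killed by a nonzero $c\in\mathbb C[x]$. Therefore
$$\varepsilon_\mu\psi|_O\in c^{-1}G_\mu\cap G_\mu[1/D]=G_\mu .$$
So we can subtract an element of the image of $\theta$ to make $\psi$ vanish on $O$. The claim follows by induction.

Condition (4) now says that the equivariant map $s_w$ vanishes modulo $\mathfrak m$. By freeness, its reduction modulo $\mathfrak m$ is the non-equivariant map $s_w$. ∎

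### Local equations

Since $w$ is sorted, the opposite cell through $F^w$ is
$$N=\{(1+\xi)^{-1}F^w:\ \xi_{pp'}=0\text{ unless }p\succ p'\}.$$
It is transverse to all cells, and is stratified by its intersections with them. There is a unipotent subgroup $U_w\subset B^-$ such that $U_w\times N\to X$ is an open embedding. The trace pairing gives $T_0^*N=\mathfrak n_P$.

Fix $j$, and split the span of the $e_i$ with $w_i-c_j\in\frac12+\mathbb Z$ as $V_{00}\oplus V_{10}\oplus V_{01}\oplus V_{11}$. Here the first index is $1$ when $w_i-c_j>0$, and the second is $1$ when $\lambda_i-d_j>0$. Write $v_j=A_j+u_j\in V_{00}\oplus V_{10}$. This gives a decomposition $\mathbb E=\mathbb A\oplus\mathbb E'$.

The equations of $Z$ over $N$ say that the $10$- and $11$-components of $(1+\xi)v_j$ vanish. The $10$-component determines $u_j=\varphi_j(\xi,A_j)$, a polynomial map that is linear in $A_j$ and vanishes at $\xi=0$. The remaining equations are
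$$\sigma_j(\xi,A_j):=\xi_{11,00}A_j+\xi_{11,10}\varphi_j(\xi,A_j)=0.\tag{5}$$
Thus $Z|_N$ is identified with the set of $(\xi,A)\in N\times\mathbb A$ satisfying (5).

## 5. Dominance implies (V)

**Proposition 8.** *If $(A,B)\mapsto AB\in\mathfrak n_P$ is dominant, then (V) holds.*

*Proof.* The closures of the conormal bundles of the strata other than $\{0\}$ meet $T_0^*N$ in a proper closed subset. Choose $(A,B)$ with $AB$ outside this subset. Let $N_A\subset N$ be the locus (5) for this $A$. Regard the $j$-th row $B_j$ of $B$ as a linear form on $V_{11}$, and put
$$f(\xi)=\sum_jB_j\big(\sigma_j(\xi,A_j)\big)=\mathrm{tr}(\xi AB)+O(\xi^2).$$
Then $f$ vanishes on $N_A$, and $df_0=AB$. By the choice of $(A,B)$, the origin is an isolated stratified critical point of $f$.

Let $\nu\neq w$ and $\mathcal K=\mathrm{IC}_\nu|_N[-\dim C_w]$. This complex is perverse, and its stalk at $0$ lies in negative degrees. The vanishing cycle complex $(R\Gamma_{\{\mathrm{Re}f\ge0\}}\mathcal K)|_{f=0}$ is perverse [KS, §10.3], and near $0$ it is supported at $0$. So its stalk lies in degree zero. Consequently the composite
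$$H^k_{N_A}(N;\mathcal K)\to H^k(R\Gamma_{\{\mathrm{Re}f\ge0\}}\mathcal K)_0\to H^k(\mathcal K_0)\tag{6}$$
is zero for every $k$.

Given $\beta\in H^*_Z(X\times\mathbb E;\mathrm{IC}_\nu)$, restrict it to $N\times(A+\mathbb E')$. The change of variables $u\mapsto u-\varphi(\xi,A)$ turns the support into $N_A\times\{0\}$, and is the identity at $\xi=0$. By the Thom isomorphism we obtain a class in $H^*_{N_A}(N;\mathcal K)$ whose stalk at $0$ is $s_w(\beta)$. This stalk vanishes by (6). ∎

## 6. (V) implies separation

**Proposition 9.** *If $Q$ does not separate $P$, then (V) fails.*

*Proof.* Choose violating $k$-element sets $S,S'$. We may take them in one congruence class, since the counts add over classes. Let $Q_0\subset Q$ consist of the elements between $S$ and $S'$, so that $|Q_0|<k$. Let $P_0$ consist of the elements $t\in P$ in this class with $p'\le t\le p$ coordinatewise for some $p\in S$, $p'\in S'$.

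Write $X_0,Z_0,\mathbb E_0,\mathbb A_0,N_0,B_0^-$ for the objects of §4 attached to $(P_0,Q_0)$. Adding the remaining coordinates of $F^w$ embeds $X_0$ in $X$, and embeds $N_0$ in $N$ as a coordinate subspace.

Write $\mathbb A=\mathbb A_0\oplus\mathbb A_1$, with $\mathbb A_1$ the coordinate complement. If $q_j\notin Q_0$, then $P_0$ has no element above $q_j$ or no element below it. In either case $\sigma_j$ vanishes identically on $N_0$. So (5) gives
$$Z|_{N_0}\cong Z_0|_{N_0}\times\mathbb A_1 .\tag{7}$$

*Step 1: each stratum of $N_0$ is open in a stratum of $N$.*

Let $\mu$ label a nonempty stratum of $N_0$, and put $\mu_l=w_l$ for $p_l\notin P_0$. This stratum is contained in $C_\mu\cap N$, which is smooth of dimension $\mathrm{codim}\,C_w-\mathrm{codim}\,C_\mu$. The same formula holds in $X_0$. It therefore suffices to show the following: for each $p_l\notin P_0$ in our class, the number of pairs in (3) joining $l$ to an index of $P_0$ is the same for $\mu$ as for $w$.

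Below, $i$ ranges over the indices of $P_0$. By convexity of $P_0$, either $w_i<w_l$ for all $i<l$, or $w_i>w_l$ for all $i>l$. Take the first case; the second is symmetric. Since $F^w$ lies in the closure of the cell of $\mu$ in $X_0$, the Bruhat inequalities give $\mu_i<w_l$ for all $i<l$. The number of pairs is therefore
$$\#\{i:\mu_i<w_l\}-\#\{i:i<l\}.$$
This is the same for $\mu$ and for $w$.

*Step 2: a smooth variety whose pushforward has no summand $\mathrm{IC}_w$.*

For $v\in\mathbb E_0$, put $U_a(v)=\mathrm{span}\{v_j:c_j-\frac12\le a\}$. Let $\mathbb E^\circ$ be the set of smooth points of $\overline{B_0^-\mathbb A_0}\subset\mathbb E_0$ at which all $\dim U_a$ take their generic values on this irreducible variety. It is open, dense and $B_0^-$-stable, so it meets $\mathbb A_0$.

By equivariant resolution of singularities, $\mathbb E^\circ$ has a smooth projective $B_0^-$-equivariant compactification $\overline{\mathbb E}$ on which the $U_a$ extend to subbundles of the trivial bundle. Define
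$$Y_0=\{(e,F)\in\overline{\mathbb E}\times X_0:\ U_a(e)\subset F_a\text{ for all }a\},\qquad f:Y_0\to X_0 .$$
Choosing the $F_a$ from the top down exhibits $Y_0$ as a tower of Grassmann bundles over $\overline{\mathbb E}$. So $Y_0$ is smooth, irreducible and projective. By the decomposition theorem and equivariance, $Rf_*\mathbb C$ is a sum of shifted intersection complexes of Schubert varieties.

The complex $\mathrm{IC}_w$ does not occur. To see this, identify covectors on $X_0$ with endomorphisms $\zeta$ of $\mathbb C^{P_0}$. A covector in the singular support of $Rf_*\mathbb C$ annihilates the image of $df$ at some point $(e,F)$ [KS, §5.4]. Let $U(e)$ be the largest of the $U_a(e)$. The fibre of $Y_0$ over $e$ is stable under the group fixing $U(e)$ pointwise. So $\mathrm{tr}(\zeta\eta)=0$ whenever $\eta U(e)=0$. This means $\mathrm{im}\,\zeta\subset U(e)$, and hence
$$\mathrm{rank}\,\zeta\le|Q_0|<k.$$
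But the singular support of $\mathrm{IC}_w$ contains the conormal space $\mathfrak n_{P_0}$ at $F^w$. The bijection $S\to S'$ gives an element of rank $k$ in that space.

*Step 3: passage to $X$.*

Let $Y_N=f^{-1}(N_0)$. It is smooth and irreducible, by equivariance and the product chart on $X_0$. The map $U_w\times Y_N\to U_w\times N$ is proper. Extend it to a map $g:Y\to X$, where $Y$ is a smooth projective compactification of $U_w\times Y_N$.

Apply the decomposition theorem to $Rg_*\mathbb C$. A simple summand whose support meets the chart $U_w\times N$ is determined by its restriction to that chart. By Steps 1 and 2, every such summand is a shift of some $\mathrm{IC}_\nu$ with $\nu\ne w$. The other summands have zero stalk at $F^w$. So it suffices to prove that $s_w\neq0$ for $\mathcal K=Rg_*\mathbb C$.

*Step 4: a class with nonzero stalk.*

Let $Y_N^\circ$ be the part of $Y_N$ over $\mathbb E^\circ$. Its points are pairs $(v,F)$ with $(F,v)\in Z_0$. By (7), a point $z\in Y_N^\circ$ and a vector $A_1\in\mathbb A_1$ determine a vector $v(z,A_1)\in\mathbb E$ in the fibre of $Z$ over $f(z)$. Let $\Sigma\subset Y\times\mathbb E$ be the closure of
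$$\big\{\big((u,z),\,u\cdot v(z,A_1)\big):\ u\in U_w,\ z\in Y_N^\circ,\ A_1\in\mathbb A_1\big\}.$$
It lies over $Z$ and has dimension $\dim Y+\dim\mathbb A_1$. By proper base change, its cycle class is an element $\beta\in H^*_Z(X\times\mathbb E;Rg_*\mathbb C)$.

Let $\alpha\subset g^{-1}(F^w)$ be the closure of $\{(A,F^w):A\in\mathbb A_0\cap\mathbb E^\circ\}$. It is projective, of dimension $\dim\mathbb A_0$. Fix $A\in\mathbb A_0\cap\mathbb E^\circ$. By the definition of $s_w$, the pairing $\langle s_w(\beta),[\alpha]\rangle$ is the intersection number of $\Sigma$ and $\alpha\times(A+\mathbb E')$. These subvarieties have complementary dimensions in the smooth variety $Y\times\mathbb E$.

A point of their intersection has $\mathbb E$-coordinate in $Z_w\cap(A+\mathbb E')=\{A\}$. Write it as a limit of points of the displayed set. Then $u\to1$ and $f(z)\to F^w$, and by (7) the $\mathbb E^\circ$-coordinate of $z$ tends to $A$. Since $A\in\mathbb E^\circ$, it follows that $z\to(A,F^w)$.

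So the intersection is exactly the point $((A,F^w),A)$. An isolated intersection of subvarieties of complementary dimension in a smooth variety has positive multiplicity. Hence $s_w(\beta)\ne0$. ∎

## 7. Proof of Theorem 1

By (2) and Proposition 7, condition (a) says that both $(P,Q)$ and $(-Q,-P)$ have property (V). Negation reverses the order. So the map $AB$ for $(-Q,-P)$ is the transpose of the map $BA$ for $(P,Q)$. Likewise, $-P$ separates $-Q$ exactly when $P$ separates $Q$.

Proposition 8 now gives (c)⇒(a), Proposition 9 gives (a)⇒(b), and Proposition 3 gives (b)⇒(c). ∎

## References

- [AG] A. Aizenbud, D. Gourevitch, Multiplicity one theorem for $(\mathrm{GL}_{n+1}(\mathbb R),\mathrm{GL}_n(\mathbb R))$, *Selecta Math.* 15 (2009).
- [BG] J. Bernstein, S. Gelfand, Tensor products of finite and infinite dimensional representations of semisimple Lie algebras, *Compositio Math.* 41 (1980).
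- [BM] T. Braden, R. MacPherson, From moment graphs to intersection cohomology, *Math. Ann.* 321 (2001).
- [Bo] P. Boisseau, PhD thesis; see the account in [CC, §1].
- [BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, Relative Langlands duality, arXiv:2409.04677.
- [CC] C. Chen, R. Chen, Non-tempered Gan–Gross–Prasad conjecture for Archimedean general linear groups, arXiv:2507.04355.
- [Ch1] K. Y. Chan, Quotient branching law for $p$-adic $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$ I, arXiv:2212.05919.
- [Ch2] K. Y. Chan, Ext-multiplicity theorem for standard representations of $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$, arXiv:2104.11528.
- [CHM] W. Casselman, H. Hecht, D. Miličić, Bruhat filtrations and Whittaker vectors for real groups, *Proc. Sympos. Pure Math.* 68 (2000).
- [CPS] J. Cogdell, I. Piatetski-Shapiro, Remarks on Rankin–Selberg convolutions, in *Contributions to Automorphic Forms, Geometry, and Number Theory* (2004).
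- [Du] M. Duflo, Représentations irréductibles des groupes semi-simples complexes, *Lecture Notes in Math.* 497 (1975).
- [Fi] P. Fiebig, Sheaves on moment graphs and a generalization of Verma flags, *Adv. Math.* 217 (2008).
- [GGP] W. T. Gan, B. Gross, D. Prasad, Branching laws for classical groups: the non-tempered case, *Compositio Math.* 156 (2020).
- [GS] D. Gourevitch, E. Sayag, with an appendix by I. Karshon, Annihilator varieties of distinguished modules of reductive Lie algebras, *Forum Math. Sigma* 9 (2021).
- [Ja] H. Jacquet, Archimedean Rankin–Selberg integrals, *Contemp. Math.* 489 (2009).
- [Jn] J. C. Jantzen, *Einhüllende Algebren halbeinfacher Lie-Algebren*, Springer, 1983.
- [Kn] F. Knop, Der Zentralisator einer Liealgebra in einer einhüllenden Algebra, *J. Reine Angew. Math.* 406 (1990).
- [KoS] T. Kobayashi, B. Speh, *Symmetry Breaking for Representations of Rank One Orthogonal Groups II*, Lecture Notes in Math. 2234 (2018).
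- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [Ne] Yu. A. Neretin, Restriction of representations of $\mathrm{GL}(n+1,\mathbb C)$ to $\mathrm{GL}(n,\mathbb C)$ and action of the Lie overalgebra, arXiv:1510.03611.
- [Pa] B. Pattanayak, Quotient branching laws and unitary Gan–Gross–Prasad relevance for general linear groups, arXiv:2512.11696.
- [So] W. Soergel, Kategorie $\mathcal O$, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe, *J. Amer. Math. Soc.* 3 (1990).
- [SZ] B. Sun, C.-B. Zhu, Multiplicity one theorems: the Archimedean case, *Ann. of Math.* 175 (2012).
- [Wa] N. Wallach, *Real Reductive Groups II*, Academic Press, 1992.
- [WZ] K. Wu, H. Zhang, Archimedean Bernstein–Zelevinsky theory and homological branching laws, arXiv:2509.08719.
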